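# Polynomial Diffeomorphisms of $\mathbf C^2$: Julia Sets on Smooth Curves

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

A polynomial diffeomorphism $f$ of $\mathbf C^2$ with positive entropy has two Julia sets, $J^+$ and $J^-$, and the usual way to look at either of them is to cut it with a complex curve. The resulting planar sets have much in common with Julia sets in one variable, and it is natural to ask which of the classical theorems remain true for them. One of the oldest goes back to Fatou [F] (see also Eremenko and van Strien [ES]): a Julia set which lies in a smooth curve lies in a circle, so the map preserves a real structure. In this paper we prove the corresponding statement in $\mathbf C^2$. The hypothesis concerns a small piece of one complex curve, and the conclusion produces a real plane which contains every bounded orbit.

Let $G^\pm$ be the Green functions of $f$. A holomorphic disk $\Gamma$ is a *transversal* to $J^+$ if $G^+|_\Gamma$ is not harmonic, and the support of $dd^c(G^+|_\Gamma)$ is then called a *slice* of $J^+$. Following Cantat and Dujardin [CD2], we say that $f$ is *unstably real* if some slice of $J^+$ is contained in a $C^1$ curve. It is *stably real* if $f^{-1}$ is unstably real. Examples are given by the real maps of maximal entropy, which are the maps with real coefficients whose entropy on $\mathbf R^2$ equals their entropy on $\mathbf C^2$. These include the real horseshoes and their limits, and they are studied in [BLS], [BS8] and [BS].

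Bedford and Kim [BK] showed that $J^+$ is never a smooth hypersurface. Cantat and Dujardin went further and showed that a slice is never a smooth curve. They also proved that, for an unstably real map, the unstable manifold of a saddle point meets $J^+$ in a totally disconnected subset of a line. They left open whether there are unstably real maps other than the conjugates of real maps of maximal entropy, and even whether an unstably real map must be stably real (see the questions in [CD2, §2]). The difficulty is that the hypothesis is one-sided. It says nothing directly about $J^-$, the stable multipliers, or the Jacobian.

We answer both questions. In Theorem 6.1 we show: *if $f$ is unstably real, then it is conjugate, by a polynomial automorphism, to a real map of maximal entropy. The same conclusion holds if the measure of maximal entropy gives positive mass to a real hypersurface of class $C^1$.* No assumption is made about hyperbolicity or the Jacobian. In one variable, [ES] also characterizes the maps with real multipliers. We do not address the analogue of that result.

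In Section 1 we recall the theorem of Cantat and Dujardin and describe $G^+$ on an unstable manifold whose slice is real. In Section 2 we show that unstably real maps are stably real. We use the critical points of $G^+$ on unstable manifolds, which were introduced in [BS5]. The imaginary part of the integral of $\partial G^+$ between two of them is a topological constant, and its first variation in the stable direction forces the stable slice onto a line.

At this stage the stable and unstable manifolds of a saddle point each carry a reflection, and the problem is to extend these reflections to $\mathbf C^2$. In Section 3 we prove a separate analyticity theorem for two transverse Cantor families of disks. In Section 4 we use it to obtain an antiholomorphic germ which commutes with $f$. In Section 5 we show that this germ is the restriction of a polynomial involution. For conjugacies which are already defined on all of $\mathbf C^2$, polynomiality was proved in [CD1]. Here the main point is the analytic continuation. In Section 6 we prove the main theorem and draw some consequences.

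## §1. Real Slices

By [FM] we may suppose that $f$ is a composition of generalized Hénon maps, of degree $d\ge2$. We begin with standard facts, for which we refer to [BS1], [FS], [HO] and [BLS]. We write $D_r=\{\zeta\in\mathbf C:|\zeta|<r\}$, and we normalize $dd^c$ so that $dd^c\log|\zeta|$ is the unit mass at $0$.

Let $K^\pm$ be the set of points with bounded forward/backward orbit. Put $J^\pm=\partial K^\pm$, $U^\pm=\mathbf C^2-K^\pm$ and $K=K^+\cap K^-$. The functions $\frac12d^{-n}\log(1+|f^{\pm n}|^2)$ converge locally uniformly to $G^\pm$. The function $G^\pm$ vanishes exactly on $K^\pm$ and satisfies $G^\pm\circ f=d^{\pm1}G^\pm$. On $U^\pm$ it is pluriharmonic, with nowhere vanishing differential. We have
$$G:=\max(G^+,G^-)=\log^+|z|+O(1).$$
We set $\mu^\pm=dd^cG^\pm$. The measure $\mu=\mu^+\wedge\mu^-$ is the unique measure of entropy $\log d$, and its support $J^*$ is not pluripolar.

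For $R>0$ let $B=\{|x|,|y|<R\}$, $V^+=\{|x|\ge\max(|y|,R)\}$ and $V^-=\{|y|\ge\max(|x|,R)\}$. We order the coordinates so that for all large $R$
$$f^{\pm1}(V^\pm)\subset V^\pm-\bar B,\qquad K^-\cap\{|x|\le2R\}\subset\{|y|<R/2\}.\tag{1.1}$$
The last inclusion holds for $K^+$ with $x$ and $y$ exchanged.

Let $p$ be a saddle point. The objects above are unchanged if $f$ is replaced by an iterate, and until §6 we make such replacements freely. So we suppose that $p$ is fixed, with multipliers $|\lambda|>1>|\kappa|$. There are bijective holomorphic immersions $\psi:\mathbf C\to W^u(p)$ and $\phi:\mathbf C\to W^s(p)$ with
$$f(\psi(\zeta))=\psi(\lambda\zeta),\qquad f(\phi(\eta))=\phi(\kappa\eta).$$
The homoclinic points of $p$ form a dense subset of $J^*$. Every transversal to $J^-$ has a transverse intersection with $W^u(p)$ (see [BLS, §9] and [DL, Lemma 5.1]).

Our starting point is the following result, which combines Proposition 2.2 and Theorem 2.7 of [CD2].

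**Theorem 1.1** (Cantat and Dujardin). *If $f$ is unstably real, then $\lambda$ is real, and $\psi^{-1}(K^+)$ is a totally disconnected subset of a line through the origin.*

In this case we pass to $f^2$ and rotate $\zeta$, so that $\lambda>1$ and $E:=\psi^{-1}(K^+)\subset\mathbf R$. We write $g=G^+\circ\psi$ and $\nu=dd^cg$. Thus $g\ge0$ is continuous and subharmonic, it vanishes exactly on $E$, it is harmonic off $E$, and $g(\lambda\zeta)=d\,g(\zeta)$. The measure $\nu$ is nonzero and has no atoms. Its support is invariant under multiplication by $\lambda$, so it accumulates at $0$.

**Lemma 1.2.** *If $f$ is unstably real, then:*

1. *$g(\bar\zeta)=g(\zeta)$.*
2. *There are points $c\in\mathbf R-E$, arbitrarily close to $0$, at which $\partial g(c)=0$ and $(g|_{\mathbf R})''(c)<0$.*
3. *For every $t$, the components of $\{g<t\}$ are bounded.*

**Proof.** Since $g$ is positive and harmonic in the upper half plane, we have $\int_1^\infty g(t)t^{-2}dt<\infty$. The integral over $[\lambda^n,\lambda^{n+1}]$ is $(d/\lambda)^n$ times the integral over $[1,\lambda]$, and the latter is positive because $E$ contains no interval. Thus $d<\lambda$, and $g$ has order $\log d/\log\lambda<1$. The Hadamard representation [HK, Chapter 4] gives
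$$g(\zeta)=g(i)+\int_E\log\left|\frac{\zeta-t}{i-t}\right|\,d\nu(t).$$
This proves (1), and it shows that $(g|_{\mathbf R})''<0$ on $\mathbf R-E$.

Let $c$ be the point where $g$ attains its maximum on some bounded component of $\mathbf R-E$. By (1) it is a critical point of $g$. So is $\lambda^{-n}c$ for every $n$, which gives (2).

Finally, take $a<0<b$ outside $E$. Then $g$ has a positive minimum $m$ on the circle with diameter $[a,b]$. On the image of this circle under multiplication by $\lambda^n$ we have $g\ge d^nm$, and (3) follows. $\square$

We will use the following coordinates at $p$ (see [DF] and [CD2, §2.2]). After multiplying the variables $\zeta$ and $\eta$ by positive constants, we can find holomorphic coordinates $(u,s)$ in which $\psi(\zeta)=(\zeta,0)$, $\phi(\eta)=(0,\eta)$, and
$$f(u,s)=\big(\lambda u(1+us\,e_1(u,s)),\ \kappa s(1+us\,e_2(u,s))\big)\tag{1.2}$$
on the unit bidisk, with $e_1$ and $e_2$ as small as we wish.

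Suppose that the points $(u_j,s_j)=f^j(u_0,s_0)$ lie in the unit bidisk for $0\le j<n$. Then $|u_j|\le\theta^{n-1-j}$ and $|s_j|\le\theta^j$ for a fixed $\theta<1$, so $|u_js_j|\le\theta^{n-1}$. It follows that
$$|u_n-\lambda^nu_0|\le\epsilon_n|\lambda^nu_0|,\qquad |s_n-\kappa^ns_0|\le\epsilon_n|\kappa^ns_0|,\tag{1.3}$$
where $\epsilon_n\le1/10$ and $\epsilon_n\to0$.

## §2. Motion of Critical Values

In this Section we suppose that $f$ is unstably real, with the normalizations of §1. We compare the local unstable manifold of $p$ with the nearby pieces of $W^u(p)$ which pass through a homoclinic orbit.

**Lemma 2.1.** *Let $\psi(\zeta_1)=\phi(\eta_1)$ be a transverse homoclinic point with $|\eta_1|<1$. Then $\zeta_1$ is real, and there is a real number $\alpha\ne0$ such that*
$$\psi_n(\zeta):=\psi(\lambda^n\zeta_1+\zeta/\alpha)=\big(\zeta+o(1),\ \kappa^n\eta_1(1+o(1))\big)$$
*uniformly on $D_{3/4}$ as $n\to\infty$.*

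**Proof.** A homoclinic point belongs to $K^+$, so $\zeta_1\in E$. By transversality we have $\psi(\zeta_1+t)=(\alpha t+O(t^2),\eta_1+O(t))$ with $\alpha\ne0$. Now
$$\psi_n(\zeta)=f^n\big(\psi(\zeta_1+\lambda^{-n}\zeta/\alpha)\big).$$
By (1.3) and induction, this orbit stays in the unit bidisk up to time $n$ when $n$ is large. The asymptotic formula then follows from (1.3).

The functions $G^+\circ\psi_n$ are harmonic off the line $\alpha\mathbf R$ and converge to $g$ on $D_{3/4}$. Since the support of $\nu$ contains nonzero real points of $D_{3/4}$, the number $\alpha$ is real. $\square$

**Theorem 2.2.** *An unstably real map is stably real.*

**Proof.** Choose $c$ as in Lemma 1.2, so small that $c'=\lambda c$ lies in $D_{1/2}$. The circle with diameter $[c,c']$ misses $E$. On a neighborhood in $\mathbf C^2$ of the $\psi$-image of its closed upper half, we choose a holomorphic function $\Phi$ with $d\Phi=2\partial G^+$. Then $c$ and $c'$ are nondegenerate critical points of $u\mapsto\Phi(u,0)$. We set
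$$I=\Phi(c',0)-\Phi(c,0),\qquad w=\Phi_s(c',0)-\Phi_s(c,0).$$

We claim that $w\neq0$. Since $\partial G^+$ does not vanish on $U^+$ and $\Phi_u(c,0)=0$, we have $\Phi_s(c,0)\ne0$. Differentiate $G^+\circ f=d\,G^+$ with respect to $s$ at $(c,0)$. Using (1.2) and $\Phi_u(c',0)=0$, we get $\kappa\Phi_s(c',0)=d\,\Phi_s(c,0)$. Thus
$$w=(d/\kappa-1)\Phi_s(c,0)\ne0.$$

Now take a homoclinic point as in Lemma 2.1, and put $g_n=G^+\circ\psi_n$. Since $\lambda^n\zeta_1$ and $\alpha$ are real, we have $g_n(\bar\zeta)=g_n(\zeta)$. Near $c$ and $c'$ the functions $g_n$ converge to $g$ with all derivatives. So $g_n|_{\mathbf R}$ has critical points $c_n\to c$ and $c_n'\to c'$. By symmetry these are critical points of $g_n$, and hence of $\Phi\circ\psi_n$. We will compute
$$I_n=\Phi(\psi_n(c_n'))-\Phi(\psi_n(c_n))$$
in two ways.

First, $I_n$ is the integral of $2\partial g_n$ along the upper semicircle from $c_n$ to $c_n'$. By symmetry, $\bar I_n$ is the integral along the lower semicircle. Thus $I_n-\bar I_n$ is the integral of the closed form $2\partial G^+$ over the $\psi_n$-image of the circle with diameter $[c_n,c_n']$. For large $n$ this loop is homotopic in $U^+$ to the $\psi$-image of the circle with diameter $[c,c']$. We conclude that
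$$\operatorname{Im}I_n=\operatorname{Im}I\quad\text{for all large }n.\tag{2.1}$$

Second, critical values do not depend on the parametrization of a curve. By Lemma 2.1, $\psi_n(D_{3/4})$ contains a graph $s=a_n(u)$ over $D_{1/2}$, with $a_n=\kappa^n\eta_1(1+o(1))$. Near $c$ and $c'$ we have, uniformly,
$$\Phi(u,a_n(u))=\Phi(u,0)+\kappa^n\eta_1\Phi_s(u,0)+o(|\kappa|^n).$$
By nondegeneracy, the critical points of this function lie within $O(|\kappa|^n)$ of $c$ and $c'$. This displacement contributes only $o(|\kappa|^n)$ to the critical values. Thus
$$I_n=I+\kappa^n\eta_1w+o(|\kappa|^n).\tag{2.2}$$

By (2.1) and (2.2), the argument of $\kappa^n\eta_1w$ tends to $0$ modulo $\pi$. Comparing consecutive terms, we see that $\kappa$ is real, and then that $\eta_1w$ is real.

The number $w$ does not depend on the homoclinic point. So all transverse intersections of $\phi(D_1)$ with $W^u(p)$ lie on the curve $\phi(w^{-1}\mathbf R)$. Any small disk in $\phi(D_1)$ about a point of the slice of $J^-$ is a transversal, so it contains such an intersection. Hence the slice lies on this curve. $\square$

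## §3. Separate Analyticity

In this Section we prove an extension theorem for functions which are holomorphic along two families of disks. When the disks are parallel to the axes, this is a case of the classical cross theorem (see [JP]). Related results for foliations are due to Journé [J], de la Llave [L] and Chirka [Ch]. Our families are of Cantor type, and no transverse smoothness is assumed.

Let $\Omega$ be the set of sequences $\omega=(\omega_1,\omega_2,\dots)$ of $0$'s and $1$'s with finitely many $1$'s. For $\omega\ne\omega'$, let $j(\omega,\omega')$ be the first index at which they differ. For $0<\gamma<1$, a *$\gamma$-family over $D_R$* is a collection of functions $a_\omega$, $\omega\in\Omega$, each holomorphic near $\bar D_R$, such that on $\bar D_R$
$$|a_\omega|\le1,\qquad|a_\omega-a_{\omega'}|\ge\gamma^{j(\omega,\omega')}.$$

**Theorem 3.1.** *For each $\gamma$ there is an $R$ with the following property. Let $\{a_\omega\}$ and $\{b_\omega\}$ be $\gamma$-families over $D_R$. Let $F$ be a bounded function on the union of the graphs $s=a_\omega(u)$ and $u=b_\omega(s)$, holomorphic on each graph. Then there is a holomorphic function on $D_2\times D_2$ which agrees with $F$ wherever both are defined.*

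**Proof.** We may suppose that $|F|\le1$. Put $C=4/\gamma^2$, $T=48C$ and $R=2T^2$.

Fix $m$. Let $\Omega_m$ consist of the $N=2^m$ sequences which vanish after the $m$th place, and set
$$P=\prod_{\omega\in\Omega_m}(s-a_\omega(u)),\qquad Q=\prod_{\omega\in\Omega_m}(u-b_\omega(s)).$$
For $\omega\in\Omega_m$ there are $2^{m-j}$ elements $\omega'\in\Omega_m$ with $j(\omega,\omega')=j$. Since $\sum_j j2^{m-j}\le2N$, we have
$$|P_s(u,a_\omega(u))|\ge\gamma^{2N}.\tag{3.1}$$

By the Cauchy estimates, graphs from the two families meet transversally. So the curve $\{PQ=0\}$ has only nodes as singularities, and $F$ is a holomorphic function on it. By Cartan's Theorem B, this function has a holomorphic extension $F_m$ to a neighborhood of $\bar D_R\times\bar D_R$. We expand
$$\frac{F_m}{PQ}=\sum_{j,k\in\mathbf Z}e_{jk}u^{-j}s^{-k},\qquad2\le|u|,|s|\le R.$$
The terms with $j,k\le0$ sum to a function which is holomorphic near the closed bidisk. We subtract its product with $PQ$ from $F_m$. So we may suppose that $e_{jk}=0$ unless $\max(j,k)\ge1$.

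Fix $k\ge1$ and $u$ with $2\le|u|\le R$. Then $|Q(u,s)|\ge(|u|/2)^N$ for $|s|\le R$. By the residue theorem, the coefficient of $s^{-k}$ is
$$\sum_je_{jk}u^{-j}=\sum_{\omega\in\Omega_m}\frac{F\,s^{k-1}}{P_s\,Q}\bigg|_{s=a_\omega(u)}.$$
By (3.1) this is bounded in modulus by $N\gamma^{-2N}(2/|u|)^N\le C^N|u|^{-N}$. Thus $|e_{jk}|\le C^N\rho^{j-N}$ for every $\rho\in[2,R]$. The symmetric estimate holds when $j\ge1$. So in all cases
$$|e_{jk}|\le C^N\rho^{\,l-N},\qquad l=\min(j,k),\quad2\le\rho\le R.\tag{3.2}$$

We use (3.2) with $\rho=R$ when $l\le N$, and with $\rho=2$ when $l>N$. The sum of $T^{-j-k}$ over the pairs with $\min(j,k)=l$ is at most $4T^{-2l}$. So on the torus $|u|=|s|=T$ we have
$$\left|\frac{F_m}{PQ}\right|\le4C^NT^{-2N}\Big(\sum_{l\le N}2^{l-N}+\sum_{l>N}(2/T^2)^{l-N}\Big)\le12\,C^NT^{-2N}.$$
On this torus $(T/2)^{2N}\le|PQ|\le(2T)^{2N}$. Hence $|F_m|\le12(4C)^N$ on $\bar D_T\times\bar D_T$.

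The difference $F_{m+1}-F_m$ is divisible by $PQ$, and it is bounded by $24(4C)^{2N}$ on this bidisk. We apply the maximum principle to the quotient. Since $|PQ|\le3^{2N}$ on $D_2\times D_2$, we obtain there
$$|F_{m+1}-F_m|\le24\,(24C/T)^{2N}=24\cdot4^{-N}.$$
So $F_m$ converges uniformly on $D_2\times D_2$, and the limit agrees with $F$ on every graph. $\square$

## §4. A Local Reflection

In this Section and the next we suppose that $f$ is unstably real. By Theorem 2.2, the results of §1 apply to $f^{-1}$ as well. So we may suppose that $0<\kappa<1$ and $\phi^{-1}(K^-)\subset\mathbf R$. We define reflections of $W^u(p)$ and $W^s(p)$ by
$$\rho^u(\psi(\zeta))=\psi(\bar\zeta),\qquad\rho^s(\phi(\eta))=\phi(\bar\eta).$$
They commute with $f$, they preserve $G$ by Lemma 1.2, and they fix every point of $W^u(p)\cap W^s(p)$. We will show that they are induced by a single antiholomorphic germ.

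We start with a form of the horseshoe construction. We keep the coordinates $(u,s)$, and $0\omega$ denotes the sequence $\omega$ preceded by a $0$.

**Lemma 4.1.** *After $f$ is replaced by any sufficiently high iterate, there are $\gamma\in(0,1)$ and holomorphic functions $a_\omega:D_{1/2}\to\bar D_{1/4}$, $\omega\in\Omega$, with the following properties.*

1. *The graphs $\Gamma_\omega=\{s=a_\omega(u)\}$ are disjoint disks in $W^u(p)$, and $a_{00\dots}=0$.*
2. *$f^{-1}(\Gamma_{0\omega})\subset\Gamma_\omega$, and $a_{0\omega}(0)=\kappa\,a_\omega(0)$.*
3. *$|a_\omega(0)-a_{\omega'}(0)|\ge\gamma^{j(\omega,\omega')}$.*

**Proof.** Take a transverse homoclinic point $q\in D_{1/2}\times\{0\}$, and small disjoint compact neighborhoods $B_0$ of $p$ and $B_1$ of $q$. Call a disk *horizontal* if it is the graph of a holomorphic function $D_{1/2}\to\bar D_\epsilon$.

By the inclination lemma, the following holds if $\epsilon$ is small and $k$ is then sufficiently large. For every horizontal disk $\Gamma$ and for $i=0,1$, the set $f^k(\Gamma\cap B_i)$ contains a horizontal disk $S_i\Gamma$. For $S_0\Gamma$ we take the disk through the image of $\Gamma\cap\{u=0\}$. In particular, $S_0$ fixes $D_{1/2}\times\{0\}$.

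Replace $f$ by $f^k$, and set $\Gamma_\omega=S_{\omega_1}\cdots S_{\omega_m}(D_{1/2}\times\{0\})$ for large $m$. Then (2) holds, and $f^{-j}(\Gamma_\omega)\subset B_{\omega_j}$ for all $j\ge1$. This shows that the disks are disjoint. It also gives (3), since $f^{-1}$ is Lipschitz on bounded sets and $B_0$ is at positive distance from $B_1$. $\square$

We apply the Lemma also to $f^{-1}$, with the same iterate and the same $\gamma$. This gives graphs $u=b_\omega(s)$ in $W^s(p)$.

**Proposition 4.2.** *There are a bidisk $\mathcal N$ about $p$ and an antiholomorphic map $\sigma:\mathcal N\to\mathbf C^2$ whose germ at $p$ commutes with $f$. It agrees with $\rho^u$ on the $u$-axis and on a sequence of disjoint graphs $\Gamma_i\subset W^u(p)$ which converge to the $u$-axis. The corresponding statement holds for $\rho^s$ and the $s$-axis.*

**Proof.** Let $R$ be the radius which Theorem 3.1 assigns to $\gamma^2$. For large $n$ we set $r=\kappa^n$ and
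$$\tilde a_\omega(u)=r^{-1}a_{0^n\omega}(ru).$$
We claim that this is a $\gamma^2$-family over $D_R$.

For $\omega\ne\omega'$, the function $H=-\log|a_{0^n\omega}-a_{0^n\omega'}|$ is positive and harmonic on $D_{1/2}$. We have $H(0)=\log(1/r)+H_0$, where $H_0=-\log|a_\omega(0)-a_{\omega'}(0)|\ge\log2$. For $|u|\le Rr$, Harnack's inequality gives
$$|H(u)-H(0)|\le8Rr\,(\log(1/r)+H_0)\le H_0/2,$$
provided that $n$ is large, independently of $\omega$ and $\omega'$. Thus on $\bar D_R$
$$\gamma^{2j(\omega,\omega')}\le e^{-3H_0/2}\le|\tilde a_\omega-\tilde a_{\omega'}|\le1.$$
Taking $\omega'=00\dots$ we also get $|\tilde a_\omega|\le1$, which proves the claim. The same holds for the functions $\tilde b_\omega$ defined in the same way.

Consider the map which equals $\rho^u$ on the graphs of the $a_{0^n\omega}$ and $\rho^s$ on the graphs of the $b_{0^n\omega}$. It is well defined, since both reflections fix the intersection points. It is bounded, since it preserves $G$. We apply Theorem 3.1 to the complex conjugates of its two components. This extends it to an antiholomorphic map $\sigma$ on $\{|u|,|s|<2r\}$.

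For $i\ge n$ let $\Gamma_i=\Gamma_{0^i100\dots}$. These graphs converge to the $u$-axis, and $f^{-1}(\Gamma_{i+1})\subset\Gamma_i$. So in a small bidisk $\mathcal N$ about $p$, the maps $\sigma$ and $f\sigma f^{-1}$ agree on $\Gamma_{i+1}$ for all $i\ge n$. Hence they agree on all of $\mathcal N$. $\square$

For $z\in W^u(p)$ we let $\sigma^u_z$ be the germ at $z$ of $f^n\sigma f^{-n}$, with $n$ large. This is independent of $n$. For $z\in W^s(p)$ we define $\sigma^s_z$ in the same way, using $f^{-n}\sigma f^n$.

**Lemma 4.3.** *If $z\in W^u(p)\cap W^s(p)$, then $\sigma^u_z=\sigma^s_z$.*

**Proof.** The intersection at $z$ may be tangential. However, the two local branches through $z$ are distinct, because $E$ has no interior. So we can choose small disks $\Delta^u\subset W^u(p)$ and $\Delta^s\subset W^s(p)$ about $z$ whose closures meet only at $z$. We take them inside a ball on which both germs are defined.

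The images of the $\Gamma_i$ under a fixed iterate of $f$ contain disjoint disks $\Delta^u_i\to\Delta^u$, on which $\sigma^u_z=\rho^u$. Similarly there are disjoint disks $\Delta^s_j\to\Delta^s$ on which $\sigma^s_z=\rho^s$. Isolated intersections of holomorphic curves persist. So $\Delta_i^u$ meets $\Delta_j^s$ near $z$ when $i$ and $j$ are large, and the intersection points are fixed by both germs.

For fixed large $i$, we obtain in this way infinitely many points in a compact part of $\Delta^u_i$. Thus $\sigma^u_z=\sigma^s_z$ on $\Delta_i^u$. Since this holds for all large $i$, the germs are equal. $\square$

## §5. Continuation to $\mathbf C^2$

In this Section we extend $\sigma$ to all of $\mathbf C^2$. The dynamics carries $\sigma$ to thin tubes around closed curves in $W^u(p)$ and $W^s(p)$. The defining functions of these curves give a branched covering of a bidisk, and the tubes contain the preimage of a Reinhardt cross. We will see that the envelope of this cross is large.

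We use the convergence theorem of [BS3, §1] (see also [FS]). It says that if $S$ is a positive closed $(1,1)$-current on an open subset of $\mathbf C^2$, and $\chi\ge0$ is a test function on that set, then
$$d^{-n}f^n_*(\chi S)\to\Big(\int\chi S\wedge\mu^+\Big)\mu^-.\tag{5.1}$$

**Lemma 5.1.** *Let $B$ be a bidisk as in (1.1), let $L\subset B$ be compact, and let $\delta>0$. There are a holomorphic function $X$ on $B$, a number $a>0$ and an open set $\mathcal T\subset B\cap\{G^-<\delta\}$ such that:*

1. *$p\in\{X=0\}\subset\mathcal T\cap W^u(p)$.*
2. *There is an antiholomorphic map on $\mathcal T$ whose germ at each $z\in\{X=0\}$ is $\sigma^u_z$.*
3. *$a^{-1}\log|X|\le G^-+\delta$ on $L$, and $a^{-1}\log|X|\ge G^--\delta$ on $L-\mathcal T$.*

**Proof.** Let $O$ be the component of $\{|x\circ\psi|<2R\}$ which contains $0$. By (1.1), $\psi(O)$ is bounded, so $O$ is bounded by Lemma 1.2. Thus $x\circ\psi:O\to D_{2R}$ is proper, and $A=\psi(O)$ is a closed nonsingular curve in $D_{2R}\times\mathbf C$. It is the divisor of a monic polynomial $P$ in $y$, with coefficients holomorphic in $x$.

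Choose $k$ so that $f^{-k}(\bar A)$ lies in the $u$-axis inside $\mathcal N$. Then $f^k\sigma f^{-k}$ is defined on $f^k(\mathcal N)$ and has germ $\sigma^u_z$ at each $z\in A$. Choose $\epsilon>0$ so that
$$\mathcal T_0:=\{|x|\le R,\ |P|\le\epsilon\}\subset f^k(\mathcal N)\cap\{|y|<R\}.$$
Let $\ell(\tau)\ge\log|\tau|$ be a smooth subharmonic function on $\mathbf C$ which equals $\log|\tau|$ for $|\tau|\ge\epsilon/2$ and is strictly subharmonic near $0$. On $B$ we set
$$S=dd^c(\ell\circ P),\qquad h=\ell\circ P-\log|P|\ge0.$$
Both vanish outside $\mathcal T_0$.

By (1.1), the set $Z=\mathcal T_0\cap f^{-1}(\bar B)$ is a compact subset of $B$, and it contains $\mathcal T_0\cap f^{-n}(\bar B)$ for all $n\ge1$. Thus $B\cap f^n(\mathcal T_0)$ is closed in $B$ and is contained in $B_n:=B\cap f^n(B)$. Consequently $A_n=\{z\in B_n:P(f^{-n}z)=0\}$ is a closed curve in $B$. Further, the form $f^n_*S$ and the function $h_n=h\circ f^{-n}$ extend by zero from $B_n$ to $B$.

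On $B_n$ we have $G^-=O(d^{-n})$. So $B_n\subset\{|y|<R/2\}$ for large $n$, by (1.1). Hence $A_n$ is the divisor of a monic polynomial $P_n$ in $y$. The function
$$v_n=d^{-n}(\log|P_n|+h_n)$$
extends smoothly across $A_n$, and on $B$ we have $dd^cv_n=d^{-n}f^n_*(\chi S)$. Here $\chi\ge0$ is a test function on $B$ which equals $1$ near $Z$.

By (5.1), $dd^cv_n\to c_0\mu^-$ with $c_0=\int\chi S\wedge\mu^+$. If $c_0$ were zero, then near $p$ the function $G^+$ would be harmonic on almost every level curve of $P$. By continuity it would be harmonic on $A$ near $p$. This is false, since $0$ belongs to the support of $\nu$. So $c_0>0$.

Since $P_n$ is monic, $v_n(x,\cdot)$ is the logarithmic potential of its Laplacian in $y$. These Laplacians are supported in $\{|y|\le R/2\}$, and they converge weakly as measures on $B$. So $v_n$ converges in the sense of distributions, and hence in $L^1_{loc}(B)$. The limit has the form $c_0G^-+\operatorname{Re}H$, with $H$ holomorphic on $B$.

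The convergence is in fact locally uniform. Since $\chi S$ is smooth with compact support, we have $\chi S\le C\,dd^c\log(1+|z|^2)$ for some $C$. So the functions
$$Cd^{-n}\log(1+|f^{-n}|^2)-v_n$$
are also plurisubharmonic, and their first terms converge locally uniformly to $2CG^-$. This sequence and the sequence $v_n$ both have continuous limits in $L^1_{loc}$. Hartogs' lemma, applied to each of them, gives the required lower and upper bounds for $v_n$.

For large $n$ we now take
$$X=P_ne^{-d^nH},\qquad a=c_0d^n,\qquad\mathcal T=\{z\in B_n:|P(f^{-n}z)|<\epsilon\}.$$
Then (1) holds, and the map in (2) is $f^{n+k}\sigma f^{-n-k}$. Finally,
$$a^{-1}\log|X|=c_0^{-1}(v_n-\operatorname{Re}H)-a^{-1}h_n,$$
and $h_n\ge0$ vanishes off $\mathcal T$. This gives (3). $\square$

**Theorem 5.2.** *The germ $\sigma$ extends to an involution of $\mathbf C^2$ whose components are polynomials in $\bar x$ and $\bar y$. This involution fixes every point of $J^*$.*

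**Proof.** Fix $t\ge1$ and $0<\delta<t/3$. Let $L=\{G\le4t\}$, and choose $B\supset L$. Let $X,a,\mathcal T$ be given by Lemma 5.1, and let $Y,b,\mathcal T'$ be the corresponding objects for $f^{-1}$. We write
$$\xi=a^{-1}\log|X|,\qquad\xi'=b^{-1}\log|Y|,$$
and we regard these both as functions on $B$ and as functions on the target of $\pi=(X,Y)$. In the target we consider the bidisk and the cross
$$\mathcal D=\{\xi<3t,\ \xi'<3t\},\qquad\mathcal X=\mathcal D\cap\{\min(\xi,\xi')<-\delta\}.$$

A point of $L$ with $G^-=4t$ is not in $\mathcal T$, so there $\xi\ge4t-\delta>3t$. Likewise $\xi'>3t$ at the points of $L$ with $G^+=4t$. Thus the restriction of $\pi$ to
$$W=\{G<4t\}\cap\pi^{-1}(\mathcal D)$$
is a proper map to $\mathcal D$. Its fibers are compact subvarieties of $\mathbf C^2$, so it is a finite branched covering. From now on $\pi$ denotes this restriction.

By (3) of the Lemma, $W\cap\{\xi<-\delta\}\subset\mathcal T$ and $W\cap\{\xi'<-\delta\}\subset\mathcal T'$. So each of these two sets carries an antiholomorphic map, given by (2). Every component of their intersection is mapped by $\pi$ onto the bidisk $\{\xi,\xi'<-\delta\}$. It therefore contains a point where $X=Y=0$. At this point the two maps have the same germ, by Lemma 4.3. So they fit together to give an antiholomorphic map on $\pi^{-1}(\mathcal X)$, which equals $\sigma$ near $p$.

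A finite map between manifolds of the same dimension is flat. So $\pi_*\mathcal O_W$ is locally free, and it is free because $\mathcal D$ is a bidisk. This means that there are $F_1,\dots,F_l\in\mathcal O(W)$ with the following property. For any open $U\subset\mathcal D$, each holomorphic function on $\pi^{-1}(U)$ can be written uniquely as $\sum(\varphi_i\circ\pi)F_i$, with $\varphi_i\in\mathcal O(U)$.

Now $\mathcal X$ is a complete Reinhardt domain, so holomorphic functions on it extend to its logarithmically convex hull $\hat{\mathcal X}$. It follows that every holomorphic function on $\pi^{-1}(\mathcal X)$ has a unique holomorphic extension to $\pi^{-1}(\hat{\mathcal X})$. The hull contains $\{\xi,\xi'<(3t-\delta)/2\}$. On $\{G\le t\}$ we have $\xi,\xi'\le t+\delta<(3t-\delta)/2$. Thus
$$\{G\le t\}\subset\pi^{-1}(\hat{\mathcal X}).$$
We apply this to the components of $\bar\sigma$. Since $t$ is arbitrary, $\sigma$ extends to every ball centered at $p$, and so to $\mathbf C^2$. By the identity theorem the extension commutes with $f$.

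Next we estimate its growth. Suppose that an entire function $F$ omits a value $\tau$ on $\pi^{-1}(\mathcal X)$. Then $1/(F-\tau)$ extends, and by uniqueness $F$ omits $\tau$ on $\pi^{-1}(\hat{\mathcal X})$. We have $\pi^{-1}(\mathcal X)\subset L\cap\{\min(G^+,G^-)<\delta\}$. Letting $\delta\to0$, we obtain
$$\max_{G\le t}|F|\le\max_{(K^+\cup K^-)\cap\{G\le4t\}}|F|.\tag{5.2}$$

Let $C_1$ be the maximum of $G\circ\sigma$ on $\{G\le1\}$. If $z\in K^-$ and $G(z)\le d^n$, then $G(f^{-n}z)\le1$. So
$$G(\sigma z)=G(f^n\sigma f^{-n}z)\le C_1d^n.$$
The same bound holds on $K^+$. By (5.2) we have $\log|\sigma|\le C_2t$ on $\{G\le t\}$, for all $t\ge1$. Since $G=\log^+|z|+O(1)$, the components of $\bar\sigma$ are polynomials.

Finally, $\sigma(\psi(\zeta))=\psi(\bar\zeta)$ holds near $0$, and hence for all $\zeta$. So $\sigma\circ\sigma$ is the identity on $W^u(p)$, in particular on the graphs $\Gamma_i$, and therefore on $\mathbf C^2$. Further, $\sigma$ fixes the homoclinic points of $p$, and these are dense in $J^*$. $\square$

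## §6. Real Mappings of Maximal Entropy

In this Section we prove the main result. Here $f$ again denotes the given map, and not an iterate.

**Theorem 6.1.** *Let $f$ be a polynomial diffeomorphism of $\mathbf C^2$ with positive entropy. The following are equivalent:*

1. *$f$ is conjugate, by a polynomial automorphism, to a real map of maximal entropy.*
2. *$f$ is unstably real.*
3. *$f$ is stably real.*
4. *$\mu(M)>0$ for some locally closed real hypersurface $M\subset\mathbf C^2$ of class $C^1$.*

**Proof.** $(2)\Leftrightarrow(3)$. This is Theorem 2.2, applied to $f$ and $f^{-1}$.

$(2)\Rightarrow(1)$. Let $\sigma$ be the involution of Theorem 5.2. The antiholomorphic maps $\sigma$ and $f^{-1}\sigma f$ both fix $J^*$ pointwise. Since $J^*$ is not pluripolar, they are equal.

The polynomials $F$ with $F\circ\sigma=\bar F$ form a real algebra whose complexification is $\mathbf C[x,y]$. By a theorem of Kambayashi [K], any such algebra is a polynomial ring $\mathbf R[F_1,F_2]$. So $(F_1,F_2)$ is a polynomial automorphism which conjugates $\sigma$ to complex conjugation. In these coordinates $f$ is real and $\mu$ is supported in $\mathbf R^2$. Thus the restriction of $f$ to $\mathbf R^2$ has entropy $\log d$.

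$(1)\Rightarrow(4)$. For a real map of maximal entropy we have $K\subset\mathbf R^2$ by [BLS, §10], and $\mathbf R^2$ lies in a real hyperplane.

$(4)\Rightarrow(2)$. We use the following facts from [BLS, §§2–3]. For $\mu$-almost every $z$ there is a splitting $\mathbf C^2=E^u_z\oplus E^s_z$, and the Pesin manifold $W^u(z)$ is conformally equivalent to $\mathbf C$. The conditional measures of $\mu$ on pieces of these manifolds are proportional to the restrictions of $\mu^+$.

For $z\in M$, the tangent space $T_zM$ cannot contain both $E^u_z$ and $E^s_z$. Since (2) and (3) are equivalent, we may replace $f$ by $f^{-1}$. So we may suppose that $E^u_z$ is transverse to $M$ for all $z$ in a set $M'\subset M$ of positive measure.

As in [BS8], we normalize the uniformization $\psi_z:\mathbf C\to W^u(z)$ by
$$\psi_z(0)=z,\qquad\max_{|\zeta|\le1}G^+(\psi_z(\zeta))=1.$$
This determines it up to rotation. We have $f(\psi_z(\zeta))=\psi_{fz}(\lambda_z\zeta)$, and $|\lambda_z|>1$ because $G^+\circ f=d\,G^+$. By Poincaré recurrence, $r_n(z):=|\lambda_z\lambda_{fz}\cdots\lambda_{f^{n-1}z}|^{-1}$ tends to $0$ almost everywhere.

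Let $\nu_z=dd^c(G^+\circ\psi_z)$. Its support contains $0$ for almost every $z$. We measure its flatness at scale $r$ by
$$\beta(z,r)=\min_\Lambda\ \frac1{r\,\nu_z(D_r)}\int_{D_r}\operatorname{dist}(\zeta,\Lambda)\,d\nu_z(\zeta),$$
where $\Lambda$ runs over the real lines through $0$. This is a measurable function of $z$, and
$$\beta(f^nz,1)=\beta(z,r_n(z)).$$

For $z\in M'$, the set $\psi_z^{-1}(M)$ is a $C^1$ curve near $0$. We apply the Besicovitch density theorem to the conditional measures. It shows that this curve has $\nu_z$-density $1$ at $0$ for almost every $z\in M'$. Taking $\Lambda$ to be its tangent line, we see that $\beta(z,r)\to0$ as $r\to0$. Thus $\beta(f^nz,1)\to0$ almost everywhere on $M'$.

By Poincaré recurrence, applied to the sets $\{\beta(\cdot,1)>1/k\}$, we have $\beta(z,1)=0$ for almost every $z\in M'$. For such a point, $\psi_z(D_1)$ is a transversal whose slice lies in the image of a line. So $f$ is unstably real. $\square$

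The known properties of real maps of maximal entropy ([BLS, §10], [BS8], [BS]) now apply to all unstably real maps.

**Corollary 6.2.** *If $f$ is unstably real, then $K=J^*$, every periodic point is a saddle with real multipliers, and both $f$ and $f^{-1}$ are quasi-expanding in the sense of [BS8].*

A submanifold of positive codimension is locally contained in a hypersurface, and $J^*$ is the support of $\mu$. So we also have the following.

**Corollary 6.3.** *Suppose that $f$ is not conjugate to a real map of maximal entropy. This is the case, for instance, if its Jacobian is not real. Then no slice of $J^+$ or $J^-$ lies in a $C^1$ curve, and no nonempty open subset of $J^*$ lies in a $C^1$ submanifold of positive codimension.*
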